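# Brownian control gives the exact heavy-traffic limit of optimal average cost

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the optimal long-run average holding cost of a stochastic processing network converges, in heavy traffic, to the value of Harrison's Brownian control problem. The workload may have any dimension, the cost need not be monotone or convex, and the nominal allocation need not be unique. As an application, the optimal heavy-traffic constant of the $n\times n$ input-queued switch is $n/2+\Theta(\sqrt n)$, asymptotically half that of MaxWeight.

## 1. Introduction

Harrison [10] proposed approximating the control of a heavily loaded network by a Brownian control problem (BCP). The basic question is whether the optimal cost of the network converges to that of the BCP. To my knowledge, the best previous results are as follows.

- **One-dimensional workload.** Asymptotically optimal policies are known in many settings [3, 5], including steady-state results [9].
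- **Discounted cost.** Budhiraja and Ghosh [7] proved convergence for a broad class of unitary networks.
- **Average cost with multidimensional workload.** Budhiraja, Conroy and Johnson [6] proved that the BCP is a lower bound for resource sharing networks with linear cost and a local traffic condition. The policies of [8] attain this bound when the effective workload cost is monotone. No matching upper bound was known in general.
- **Non-unique nominal allocations.** For discounted cost, Atar, Castiel and Reiman [4] proved a lower bound for parallel server systems and attained it for two classes and two servers.

Recent computational work [2] still states the near-optimality of its BCP-based policies as a conjecture.

Theorem 1 settles the convergence question for average holding cost. It proves both bounds for networks with routing, feedback, alternative processing modes and shared resources. It needs no resource pooling, monotonicity, local traffic, uniqueness or nondegeneracy condition.

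Theorem 2 applies this to the input-queued switch with uniform Bernoulli traffic at load $1-\varepsilon$. Maguluri and Srikant [12] showed that, under MaxWeight, $\varepsilon$ times the mean total queue length tends to $n-\frac32+\frac1{2n}$. Their lower bound for all policies is $(n-1)/2$. The policy of Shah, Walton and Zhong [14] leaves the same factor of two for Poisson traffic, and the recent bounds of [1] concern the order of growth. We close this gap and find the order of the second term.

**Method.** The starting point is the approach of Helmes, Stockbridge and Zhu [11] to inventory control. They take weak limits of average expected occupation measures without any compactness for the controls. They test these limits against a smooth auxiliary function that satisfies linear inequalities in place of the Bellman equation. Bounded truncations of this function remove the need for transversality conditions.

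In their one-dimensional problem the auxiliary function is explicit. Here we construct it indirectly: if no simple review policy achieves cost $\lambda$, that failure produces an auxiliary function proving that no policy beats $\lambda$. We also use relaxed upper limits (Barles and Perthame), mollification of subsolutions (Fleming and Vermes; Krylov), and residual-time corrections of test functions (Kushner; Braverman, Dai and Miyazawa).

## 2. Model and results

There are $d$ buffers and finitely many activities $j$. Activity $j$ performs a sequence of tasks. Its $k$th task needs $v_j(k)>0$ units of effort and, on completion, adds $\xi_j(k)\in\mathbb Z^d$ to the queue-length vector $Q$. These variables are independent, with laws that depend on $\varepsilon\in(0,1)$ but not on $k$. Each activity has a fixed set of *input buffers*, outside which the coordinates of $\xi_j$ are nonnegative.

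The controller chooses effort rates $a(t)$ in a compact convex polytope $\mathcal A$ of nonnegative vectors, which contains a strictly positive vector. Interrupted tasks are resumed. An exogenous arrival stream is an activity with no input buffers and $a_j=1$ throughout $\mathcal A$. A task *starts* when its predecessor is completed, and $r_j(t)$ denotes the effort that the current task still needs. We take $Q(0)=0$.

A *policy* keeps $Q\ge0$ and is non-anticipating. That is, $(a,Q,r)$ is progressively measurable for a filtration such that, at each completion epoch $\tau$, the newly drawn $\xi$'s and $v$'s are independent with their prescribed laws given $\mathcal F_{\tau-}$.

The cost $c:\mathbb R^d_+\to\mathbb R_+$ is continuous, positive away from $0$, and positively homogeneous of degree $p\ge1$. Put
$$V_\varepsilon=\inf_{\text{policies}}\ \limsup_{t\to\infty}\frac1t\,\mathbb E\int_0^t c(Q(s))\,ds .$$
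Let $R^\varepsilon$ be the matrix with columns $R_j^\varepsilon=\mathbb E\xi_j/\mathbb Ev_j$. We make three assumptions.

**(A1)** The vectors $\xi_j$ and the moments $\mathbb Ev_j^{p+2}$ are uniformly bounded. As $\varepsilon\to0$,
$$\mathbb Ev_j\to m_j>0,\qquad R^\varepsilon=R+\varepsilon\Theta+o(\varepsilon),\qquad \operatorname{Cov}(\xi_j-R_j^\varepsilon v_j)\to m_j\Gamma_j .$$

Define the set of nominal allocations and the cone of displacements by
$$\mathcal A_0=\{a\in\mathcal A:Ra=0\},\qquad K=\{sRa:s\ge0,\ a\in\mathcal A\}.$$

**(A2)** There is $a^*\in\mathcal A_0$ with $-\Theta a^*\in\operatorname{int}K$.

**(A3)** The buffers can be numbered so that, for each $i$, some $a^i\in\mathcal A$ has $(Ra^i)_i>0$ and uses only activities whose input buffers precede $i$.

In an open multiclass or resource sharing network, (A2) says that each critical resource has spare capacity of order $\varepsilon$. Condition (A3) says that jobs can reach every buffer.

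Write $\Gamma(a)=\sum_ja_j\Gamma_j$. A control for the **BCP** consists of a filtered space with a standard Brownian motion $B$, a progressively measurable $a(t)\in\mathcal A_0$, and an adapted càdlàg process $Y$ with $Y(0-)=0$ and increments in $K$, such that
$$Z(t)=\int_0^t\Theta a(s)\,ds+\int_0^t\Gamma(a(s))^{1/2}dB(s)+Y(t)\ \ge0 .$$
Let $\gamma$ be the infimum of $\limsup_t t^{-1}\mathbb E\int_0^tc(Z)\,ds$. When $\mathcal A_0$ is a single point, this is Harrison's BCP, written in terms of the displacement $Y$ that the control produces.

Finally, let $O_\delta=(-\delta,\infty)^d$, $O=(0,\infty)^d$, and
$$L_af=\Theta a\cdot\nabla f+\tfrac12\Gamma(a):D^2f .$$
Call a function *$K$-monotone* if it is nondecreasing in every direction of $K$. Let $\mathcal D$ consist of the $f\in C_b^3(\mathbb R^d)$ that are $K$-monotone on $O_\delta$ for some $\delta>0$. Define
$$\lambda^*=\sup_{f\in\mathcal D}\ \inf_{z\ge0,\ a\in\mathcal A_0}\big(L_af(z)+c(z)\big)\ \ge 0.$$

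**Theorem 1.** *Under (A1)–(A3),*
$$\lim_{\varepsilon\to0}\varepsilon^pV_\varepsilon=\gamma=\lambda^*<\infty .$$
*For each $\lambda>\gamma$, cost at most $(\lambda+o(1))\varepsilon^{-p}$ is achieved by policies that observe only queue lengths and run an activity only when its input buffers are nonempty.*

The $n\times n$ switch has a queue for each pair $(i,j)$. In each slot it removes one packet from each queue of a chosen matching of nonempty queues. Each queue then independently receives a packet with probability $(1-\varepsilon)/n$. Let $\mathrm{OPT}(n,\varepsilon)$ be the infimum of the long-run average expected total queue length.

**Theorem 2.** *The limit $\gamma_n=\lim_{\varepsilon\to0}\varepsilon\,\mathrm{OPT}(n,\varepsilon)$ exists. There are absolute constants $c_1,c_2>0$ such that, for all $n\ge2$,*
$$\frac{n-1}2+c_1\sqrt n\ \le\ \gamma_n\ \le\ \frac{n-1}2+c_2\sqrt n .$$

The policies come from a compactness argument, so we obtain no convergence rate in $\varepsilon$.

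## 3. The lower bound

Put $Z(t)=\varepsilon Q(t/\varepsilon^2)$ and read $a$ and $r$ on the same clock. Thus $\dot r_j=-\varepsilon^{-2}a_j$ between completion epochs, and the average of $c(Z)$ is $\varepsilon^p$ times that of $c(Q)$. Constants $C$ do not depend on $\varepsilon$, which is always taken small.

Let $b=\varepsilon^{-3/4}$. Call a task *long* if $v>b$, and put $\psi(v)=(v/b)^{p+2}1_{\{v>b\}}$. By (A1),
$$\mathbb E(v_j-b)_+\le C\varepsilon^{3/2},\qquad \mathbb E\psi(v_j)\le C\varepsilon^{9/4}.\tag{1}$$
By the standard renewal bound, at most $C(\varepsilon^{-2}t+1)$ tasks start on average in an interval of length $t$, whatever the initial state. Let $\Psi(t)$ be the sum of $\psi(v)$ over all tasks started in $[0,t]$. Wald's identity gives
$$\mathbb E\Psi(t)\le C\varepsilon^{1/4}(t+1).\tag{2}$$
The same bound holds conditionally for increments of $\Psi$ after a stopping time. In particular, a long task starts in an interval of bounded length with probability $O(\varepsilon^{1/4})$.

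Define
$$\tilde Z=Z-\varepsilon\sum_jR_j^\varepsilon\,(r_j\wedge b),\qquad \hat a_j=a_j1_{\{r_j\le b\}} .$$
Then $|\tilde Z-Z|\le C\varepsilon^{1/4}$. Between epochs, $\tilde Z$ has derivative $\varepsilon^{-1}R^\varepsilon\hat a$. When a set $\mathcal C$ of activities completes tasks, $\tilde Z$ jumps by $\varepsilon\sum_{j\in\mathcal C}\zeta_j$. Here the $\zeta_j=\xi_j-R^\varepsilon_j(v_j\wedge b)$ are conditionally independent, and
$$\mathbb E\zeta_j=O(\varepsilon^{3/2}),\qquad \mathbb E\zeta_j\zeta_j^\top=m_j\Gamma_j+o(1),\qquad \mathbb E|\zeta_j|^{p+2}\le C.\tag{3}$$

**Lemma 3.** *Take any policies and any $t_\varepsilon\to\infty$. Let*
$$\mu_\varepsilon(\cdot)=t_\varepsilon^{-1}\,\mathbb E\int_0^{t_\varepsilon}1\{(\tilde Z(s),a(s))\in\cdot\}\,ds .$$
*Then for every $f\in C_b^3(\mathbb R^d)$,*
$$\int\big(\varepsilon^{-1}Ra\cdot\nabla f+L_af\big)\,d\mu_\varepsilon\to0.\tag{4}$$

*Proof.* Since $f$ is bounded, the expected change of $f(\tilde Z)$ per unit time tends to zero. We compute this change.

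By (1) and Wald's identity, the expected time average of $a_j-\hat a_j$ is $O(\varepsilon^{3/2})$. So the motion between epochs contributes
$$\int(\varepsilon^{-1}Ra+\Theta a)\cdot\nabla f\,d\mu_\varepsilon+o(1).$$
Put $g_j=\frac12\Gamma_j:D^2f$. By (3) and Taylor's formula, the conditional mean jump at an epoch is
$$\varepsilon^2\sum_{j\in\mathcal C}m_jg_j(\tilde Z_-)+o(\varepsilon^2),$$
uniformly in the state. There are $O(\varepsilon^{-2})$ epochs per unit time on average, so the errors are negligible.

To convert this sum over epochs into a time integral, consider the bounded process $\varepsilon^2g_j(\tilde Z)(r_j\wedge b)$. Its derivative between epochs is $-g_j(\tilde Z)\hat a_j+O(\varepsilon b)$. Its conditional mean jump is $\varepsilon^2m_jg_j(\tilde Z_-)1_{\{j\in\mathcal C\}}+o(\varepsilon^2)$. Hence the jumps of $f(\tilde Z)$ contribute $\sum_j\int a_jg_j\,d\mu_\varepsilon+o(1)$ per unit time. ∎

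**Proposition 4.** *We have $\liminf\varepsilon^pV_\varepsilon\ge\lambda^*$ and $\gamma\ge\lambda^*$.*

*Proof.* Write $K=\{k:y_i\cdot k\ge0\text{ for all }i\}$ with finitely many vectors $y_i$, and let $\Pi$ be the orthogonal projection onto their span. Then $\ker\Pi=K\cap(-K)$. Fix $f\in\mathcal D$. On the convex set $O_\delta$, the function $f$ and its derivatives depend only on $\Pi z$.

Take $\varepsilon\to0$ and policies whose scaled costs tend to some $\ell<\infty$. Choose $t_\varepsilon\to\infty$ so that the average cost on $[0,t_\varepsilon]$ is at most $\ell+o(1)$. Since $c(z)\ge|z|^p/C$, a subsequence of $\mu_\varepsilon$ converges weakly to a probability measure $\mu$ on $\mathbb R^d_+\times\mathcal A$ with $\int c\,d\mu\le\ell$. The first term in (4) is nonnegative for our $f$, so $\int L_af\,d\mu\le0$.

Multiplying (4) by $\varepsilon$ gives $\int Ra\cdot\nabla g\,d\mu=0$ for all $g\in C_b^3$. For $g=\arctan(y_i\cdot z)$ the integrand is nonnegative. It follows that $\Pi Ra=0$ $\mu$-almost everywhere.

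Next take $g=\phi(\Pi z)\,n\arctan(z_l/n)$ with $\phi\in C_c^\infty$, and let $n\to\infty$. This gives $\int\phi(\Pi z)Ra\,d\mu=0$. Therefore $\bar a=\mathbb E_\mu[a\mid\Pi z]$ lies in $\mathcal A_0$. Since $L_a$ is linear in $a$,
$$\ell\ \ge\int(L_af+c)\,d\mu=\int(L_{\bar a}f+c)\,d\mu\ \ge\inf_{z\ge0,\,a\in\mathcal A_0}(L_af+c).$$

In the BCP each $y_i\cdot Y$ is nondecreasing, so $\Pi Y$ has finite variation. Itô's formula in the variable $\Pi Z$ shows that $f(Z(t))-\int_0^tL_{a(s)}f(Z(s))\,ds$ is a martingale plus a nondecreasing process. As $f$ is bounded, the same lower bound follows. ∎

## 4. From a subsolution to a bounded auxiliary function

By (A3), $(Ra^i)_l\ge0$ for $l\ge i$. So $\sum_is_iRa^i$ is strictly positive when $s_1\gg\dots\gg s_d>0$. Fix a unit vector $k^+\in K\cap O$.

For $\lambda\ge0$, consider the following conditions on a function $u:O\to[-\infty,\infty)$.

**(S1)** $u$ is $K$-monotone.

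**(S2)** For each $a\in\mathcal A_0$, all but countably many $\rho\in(0,1)$, all $h>0$, and all $z$ with $\min_iz_i>2\rho$,
$$u(z)\le\mathbb E\Big[\int_0^\tau\big(c(z+X_t)-\lambda\big)dt+u(z+X_\tau)\Big].$$
Here $X$ is the Brownian motion from $0$ with generator $L_a$, and $\tau=h\wedge\inf\{t:|X_t|\ge\rho\}$.

**Proposition 5.** *If a locally bounded Borel function $u\le C(1+|z|)^{p+1}$ satisfies (S1) and (S2), then $\lambda\le\lambda^*$.*

*Proof.* Let
$$\omega(z)=\min\{|y|:y\ge0,\ y-z\in K\}.$$
This function is finite on $\mathbb R^d$ because $k^+\in K\cap O$. It is sublinear, hence Lipschitz, and it is $K$-monotone. If $y$ attains the minimum, then $u(z)\le u(y+k^+)$. Thus $u\le C(1+\omega)^{p+1}$.

*Step 1: smoothing.* Fix $\eta\in(0,1)$. Let $\mathsf Sg(z)=\int g(z+y)\varphi(y)\,dy$, where $\varphi$ is a smooth probability density compactly supported in $(\delta,2\delta)^d$. By continuity and homogeneity of $c$, we can choose $\delta$ so that $\mathsf S^2c\le c+\eta(1+c)$ on $\mathbb R^d_+$.

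The function $g=\mathsf Su$ is smooth and $K$-monotone on $O_\delta$. Integrate (S2), with $\rho<\delta/2$, against $\varphi$. Apply Dynkin's formula, divide by $\mathbb E\tau$, and let $h\to0$. This gives
$$L_ag\ge\lambda-\mathsf Sc\qquad\text{on }\mathbb R^d_+,\quad a\in\mathcal A_0.$$

*Step 2: truncation from below.* Choose $M$ with $g>-M$ on the compact set $\{z\ge0:\mathsf Sc\le\lambda\}$. Let $\Phi$ be smooth, convex and bounded below, with $0\le\Phi'\le1$ and $\Phi(x)=x$ for $x\ge-M$. On $\mathbb R^d_+$,
$$L_a\Phi(g)\ge\Phi'(g)(\lambda-\mathsf Sc)\ge\lambda-\mathsf Sc .$$
Set $G=\mathsf S(\Phi(g))$. On $O_\delta$ it is $K$-monotone, and it and its derivatives up to order three are bounded in absolute value by $C(1+\omega)^{p+1}$. On $\mathbb R^d_+$,
$$L_aG\ge\lambda-c-\eta(1+c).$$

*Step 3: truncation from above.* The function $w=1+\mathsf S\omega$ is $K$-monotone, has bounded derivatives of each positive order, and satisfies $|w-\omega|\le C$. Let $\chi$ be smooth and nonincreasing, with $\chi=1$ on $(-\infty,1]$ and $\chi=0$ on $[2,\infty)$. Define
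$$\chi_n=\chi(w/n),\qquad G_n=\chi_nG+(1-\chi_n)M_n,$$
where $M_n=Cn^{p+1}$ bounds $G$ on $\{w\le2n\}$. On $O_\delta$, the function $G_n$ and its derivatives up to order three are bounded. It is $K$-monotone because
$$\nabla G_n=\chi_n\nabla G+(G-M_n)\chi'(w/n)\nabla w/n .$$
The first two derivatives of $\chi_n$ are $O(1/n)$ and vanish outside $\{n<w<2n\}$. On the part of that set in $\mathbb R^d_+$ we have $n^p\le C(1+c)$. Hence, on $\mathbb R^d_+$,
$$L_aG_n\ge\chi_nL_aG-C(1+c)1_{\{n<w<2n\}},$$
with $C$ independent of $n$.

Choose $n_0$ with $w\le n_0$ on $\{c\le\lambda\}$. Then $\chi_n(\lambda-c)\ge\lambda-c$ for $n\ge n_0$. Let $f$ be the average of $G_n$ over $n=n_0,2n_0,\dots,2^{N-1}n_0$. The error terms have disjoint supports, so for $N\ge C/\eta$,
$$L_af\ge\lambda-c-2\eta(1+c).$$
Multiply $f/(1+2\eta)$ by a smooth cutoff supported in $O_\delta$ and equal to one on $O_{\delta/2}$. The result belongs to $\mathcal D$ and shows that $\lambda^*\ge(\lambda-2\eta)/(1+2\eta)$. Let $\eta\to0$. ∎

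## 5. The upper bound

We treat the networks and the BCP together, calling the BCP "system $\varepsilon=0$". Put
$$P(r)=\sum_j(r_j/b)^{p+1}1_{\{r_j>b\}},$$
with $P=0$ in system $0$. Note that either $P=0$ or $P\ge1$.

### Returning to a compact set

**Lemma 6.** *There are a compact set $D\subset[1,\infty)^d$ and a constant $C_0$ with the following property. For all small $\varepsilon\ge0$, some rule observing only $Z$ reaches $D$ from any state $(z,r)$ at a time $\tau_D$ satisfying*
$$\mathbb E\int_0^{\tau_D}(1+c(Z))\,dt\le W(z)+C_0P(r),\qquad W(z):=C_0(1+|z|)^{p+1}.$$

*Proof.* For constants $6\le\kappa_1\le\dots\le\kappa_d\le\Lambda$, put
$$H(z)=\sum_i\big(z_i+\Lambda e^{-\kappa_iz_i/\Lambda}\big),\qquad D=\prod_i[\Lambda/\kappa_i,\Lambda].$$
If $z\ge0$ and $z_i\le\Lambda/\kappa_i$, then (A3) gives
$$Ra^i\cdot\nabla H(z)\le C+C\sum_{l<i}\kappa_l-\kappa_i(Ra^i)_i/e ,$$
where $C$ depends only on $R$ and $\mathcal A$. Choose the $\kappa_i$ successively large, independently of $\Lambda$, so that for $z\ge0$,
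$$\begin{aligned}
z_i\le\Lambda/\kappa_i&\ \Longrightarrow\ Ra^i\cdot\nabla H\le-1,\quad k^+\cdot\nabla H\le0,\quad\partial_iH\le-1,\\
z_i\ge\Lambda&\ \Longrightarrow\ \partial_iH\ge\tfrac12 .
\end{aligned}\tag{5}$$
On $O_1$, with $C$ independent of $\Lambda$,
$$|\nabla H|\le C,\qquad|D^2H|\le C/\Lambda,\qquad(\Lambda+|z|)/C\le H\le C(\Lambda+|z|).$$
By (A2), fix $\eta\in(0,1)$ such that $-\Theta a^*+x\in K$ whenever $|x|\le\eta$.

*Case $\varepsilon>0$.* Write $-\Theta a^*-\eta e_i=s_iR\check a^i$ with $s_i\ge0$ and $\check a^i\in\mathcal A$. Outside $D$ use the following rule.

- If some $Z_i<\Lambda/\kappa_i$, use $a^i$ for the least such $i$.
- Otherwise take the least $i$ with $Z_i>\Lambda$ and use $a=(1-\varepsilon s_i)a^*+\varepsilon s_i\check a^i$. This allocation has $\varepsilon^{-1}R^\varepsilon a=-\eta e_i+o(1)$.

Every input buffer in use holds at least $1/\varepsilon$ jobs. By (5), in both cases $\varepsilon^{-1}R^\varepsilon a\cdot\nabla H(\tilde Z)\le-\eta/3$.

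Choose $C_1\ge\sup_{O_1}|R_j^\varepsilon\cdot\nabla H|$ for all $j$, and $\theta>0$ with $\theta\sum_ja_j\le\eta/12$ on $\mathcal A$. Both can be taken independent of $\Lambda$. Define
$$F=H(\tilde Z)+C_1\varepsilon\sum_j(r_j-b)_+-\theta\varepsilon^2\sum_j(r_j\wedge b).$$
Then $F\ge(\Lambda+|Z|)/C$. Between epochs $\dot F\le-\eta/4$, because the second term compensates for replacing $a$ by $\hat a$. At an epoch, (1) and (3) give the conditional bounds
$$\mathbb E\Delta F\le\varepsilon^2\big(C/\Lambda-\theta\min_jm_j+o(1)\big),\qquad\mathbb E|\Delta F|^q\le C\varepsilon^q\quad(q=2,\ p+1).$$
Taylor's formula gives
$$\Delta(F^{p+1})\le(p+1)F^p\Delta F+C\big(F^{p-1}|\Delta F|^2+|\Delta F|^{p+1}\big).$$
Since $F\ge\Lambda/C$, it follows that
$$\mathbb E\Delta(F^{p+1})\le(p+1)F^p\varepsilon^2\big(C/\Lambda-\theta\min_jm_j+o(1)\big).$$
Fix $\Lambda$ large enough to make this negative for small $\varepsilon$. Optional stopping gives $\mathbb E\int_0^{\tau_D}F^p\,dt\le CF(0)^{p+1}$. The claim follows from $1+c(Z)\le CF^p$ and $\varepsilon\le1/b$.

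*Case $\varepsilon=0$.* Use $a^*$, and choose $\dot Y\in K$ to make the total drift $-\eta'\nabla H(Z)$. This is possible for a constant $\eta'>0$ independent of $\Lambda$. Whenever $Z$ hits the boundary, jump by $k^+$. These jumps do not accumulate, because the coefficients are bounded and $k^+$ is strictly positive. By (5), they do not increase $H$.

Outside $D$ we have $|\nabla H|\ge\frac12$, so the drift of $H(Z)^{p+1}$ is at most $(p+1)H^p(-\eta'/4+C/\Lambda)$. Take $\Lambda$ large and conclude as before. ∎

### Finite plans

Fix $\lambda\ge0$. A *move* has a radius $\rho\in(0,1)$ and may start only where $\min_iZ_i>2\rho$. There are two kinds.

- A *wait* applies some $a\in\mathcal A_0$ for a time $h$.
- A *push* applies some $a\in\mathcal A$ for a time $\varepsilon s$, where $|sRa|<\rho$. In system $0$ it is the jump $sRa$.

A move is cut short when $Z$ is at distance at least $\rho$ from its starting point. Moves are therefore feasible for small $\varepsilon$.

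A *plan* is a finite decision tree that does not depend on $\varepsilon$. At each node, a finite Borel partition of the values of $Z$ determines whether to stop, or which move to make and which node to visit next. The duration and displacement of a plan are bounded. For a plan $\pi$ with duration $\tau$, define
$$J^\varepsilon_\pi(z,r)=\mathbb E_{z,r}\Big[\int_0^\tau(c(Z)-\lambda)\,dt+W(Z(\tau))\Big].$$
For $z\in O$, put
$$u(z)=\inf_\pi\ \inf_{\delta>0}\ \sup\big\{J_\pi^\varepsilon(z',r):0\le\varepsilon<\delta,\ |z'-z|<\delta,\ P(r)=0\big\}.$$
This function is upper semicontinuous. The empty plan shows that $u\le W$. Taking a finite subcover and combining the corresponding plans gives the following property.

**(G)** If $g$ is continuous and $g>u$ on a compact set $E\subset O$, then a single plan satisfies $J^\varepsilon_\pi(z,r)\le g(z)$ for all $z\in E$, all $r$ with $P(r)=0$, and all small $\varepsilon\ge0$.

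**Lemma 7.** *The function $u$ satisfies (S1) and (S2).*

*Proof.* Let $\min_iz_i>2\rho$. Take a continuous $g>u$ on the closed ball $E$ of radius $3\rho/2$ about $z$. Starting near $z$ with $P(r)=0$, make one move of radius $\rho$ and then follow the plan from (G).

The move ends in $E$. By (2), it ends with $P(r)=0$ with probability $1-o(1)$, and otherwise the value of the subsequent plan is still bounded. Hence
$$u(z)\le\limsup\ \mathbb E\Big[\int_0^\tau(c(Z)-\lambda)\,dt+g(Z(\tau))\Big],\tag{6}$$
where $\tau$ is the duration of the move. The upper limit is taken as $\varepsilon\to0$ and $Z(0)\to z$, over all initial residuals at most $b$.

Under a constant allocation, $Z-Z(0)$ is a sum of independent scaled compound renewal processes. Initial residuals at most $b=o(1/\varepsilon)$ are negligible on this scale.

For a push, the functional law of large numbers turns (6) into $u(z)\le g(z+sRa)$. For a wait, the functional central limit theorem gives $Z-Z(0)\Rightarrow X$. For all but countably many $\rho$, the exit time is an almost surely continuous functional of $X$. So (6) becomes (S2) with $g$ on the right.

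Now let $g$ decrease to the upper semicontinuous function $u$. This proves (S2), and (S1) for short steps. Subdividing a segment in $O$ gives (S1) in general. ∎

**Lemma 8.** *If $\lambda>\lambda^*$, then $u\equiv-\infty$.*

*Proof.* Let $U$ be the set of points of $O$ in every neighbourhood of which $u$ is unbounded below. It is closed in $O$, and it is nonempty by Proposition 5.

Let $z\in U$, and put $E=O\cap(z-\operatorname{int}K)$. For $x\in E$, the set $x+K$ is a neighbourhood of $z$. So (S1) gives $u=-\infty$ on $E$.

Apply (S2) with $a=a^*$, a permitted radius $\rho<\min_iz_i/2$, and $h|\Theta a^*|<\rho$. By (A2), $z+h\Theta a^*$ lies in the open set $E$. For every $z'$ near $z$, there is thus positive probability that $\tau=h$ and $z'+X_h\in E$. Hence $u(z')=-\infty$.

So $U$ is open and $u=-\infty$ on $U$. Since $O$ is connected, $U=O$. ∎

### Repeating a good plan

Let $D'\subset O$ be the closed $\frac12$-neighbourhood of $D$.

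**Proposition 9.** *If $u<-1$ on $D'$, then $\gamma\le\lambda$ and $\limsup\varepsilon^pV_\varepsilon\le\lambda$.*

*Proof.* By (G), choose a plan $\pi$ with $J^\varepsilon_\pi\le-1$ on $D'$ whenever $P(r)=0$ and $\varepsilon\ge0$ is small. First reach $D$ using Lemma 6, at finite expected cost. Then repeat the following cycle.

1. *Warm-up*, omitted in system $0$. Apply a fixed strictly positive allocation until every activity has received at least $b$ units of effort. Stop early if $Z$ moves by $\frac14$.
2. Execute $\pi$.
3. Return to $D$ using Lemma 6.

The warm-up lasts $O(\varepsilon^2b)$ and ends in $D'$. It contains $O(b)$ completions on average, so its conditional probability of stopping early is $O(\varepsilon b)\le\frac12$.

Let cycle $n$ start at time $\sigma_n$. Write $A_n$ for its holding cost, $\tau_n$ for the duration of its plan, and $P_n=P(r(\sigma_n))$. We have $\sigma_n\to\infty$ almost surely. For $\varepsilon>0$ this follows from the completed warm-ups. For $\varepsilon=0$ it follows because $\tau_n$ is bounded and $J^0_\pi\le-1$ forces $\lambda\,\mathbb E[\tau_n\mid\mathcal F_{\sigma_n}]\ge1$.

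We claim that
$$\mathbb E[A_n-\lambda\tau_n\mid\mathcal F_{\sigma_n}]\le CP_n.\tag{7}$$
By (2), the conditional mean of $P(r)$ at the end of the plan is at most $P_n+o(1)$. By Lemma 6, the left side of (7) is therefore at most $C_0P_n+o(1)$ plus the mean of $J^\varepsilon_\pi$ at the end of the warm-up. If $P_n=0$, this mean is at most $-1+o(1)$, again by (2). Otherwise it is at most $C\le CP_n$. This proves (7).

The nonnegative process $\sum_j\psi(r_j)$ starts at $\Psi(0)$ and increases only by the jumps of $\Psi$. Apart from these jumps, a completed warm-up lowers it by at least $P_n$, since $x^{p+2}-(x-1)^{p+2}\ge x^{p+1}$ for $x\ge1$. Consequently
$$\tfrac12\,\mathbb E\sum_{n:\,\sigma_n\le t}P_n\le\mathbb E\Psi(t+1)\le C\varepsilon^{1/4}(t+2).$$
Also $\sum_{\sigma_n\le t}\tau_n\le t+C$. Summing (7) over the cycles started by time $t$ gives
$$\mathbb E\int_0^tc(Z)\,ds\le C+\lambda(t+C)+C\varepsilon^{1/4}(t+2).$$
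Divide by $t$ and let $t\to\infty$. ∎

**Proof of Theorem 1.** Fix $h$ and a permitted $\rho<\frac14$. Then (S2) with $a=a^*$, together with $u\le W$, gives $u\le C-\lambda\mathbb E\tau$ on $D'$. Here $C$ and $\mathbb E\tau>0$ do not depend on $\lambda$. So Proposition 9 applies for large $\lambda$, and Proposition 4 gives $\lambda^*\le\gamma<\infty$.

By Lemma 8, Proposition 9 applies for every $\lambda>\lambda^*$. Thus $\gamma$ and $\limsup\varepsilon^pV_\varepsilon$ are at most $\lambda^*$. Proposition 4 supplies the reverse inequalities. The policies constructed above have the stated properties. ∎

## 6. The input-queued switch

This section proves Theorem 2. From the lower bound onward, constants $C$ are absolute.

### Reduction to the BCP

Use one arrival activity with $v=1$, whose increment is the Bernoulli arrival matrix. For each queue use a service activity with $v=1$ and $\xi=-e_{ij}$. The service rates range over doubly substochastic matrices, and $c$ is the total queue length.

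Every switch policy is a policy for this network. Conversely, the switch can emulate the policies of Theorem 1, as in [14]. At the end of each slot, write that slot's network effort as a convex combination of matchings, and credit each matching with its weight. In each slot, serve a matching with credit at least one, if there is one, and deduct one from its credit.

The total credit never exceeds the number of matchings plus one. The switch's cumulative service to a queue never exceeds the integer part of the effort already given to it by the network. So the emulation is feasible, and the queue lengths differ by an amount bounded independently of $\varepsilon$.

Here $\mathcal A_0$ consists of the service matrix with all entries $1/n$. The cone $K$ consists of the matrices with nonnegative row and column sums. Every entry of $\Theta a^*$ is $-1/n$, so (A2) holds. Idling verifies (A3), and (A1) is immediate. By Theorem 1, $\gamma_n$ exists and equals the BCP value.

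Put $\sigma^2=1-1/n$. The uncontrolled row and column sums are
$$X_i(t)=\sigma B_i(t)-t,\qquad X'_j(t)=\sigma B'_j(t)-t .$$
Each of $B,B'$ is a standard $n$-dimensional Brownian motion. Each pair $B_i,B'_j$ has correlation $1/n$, and $B,B'$ have the same coordinate average $\bar B$.

The BCP amounts to choosing nonnegative row sums $U$ and column sums $U'$, with equal totals, such that $U-X$ and $U'-X'$ are nonnegative and nondecreasing. Indeed, any such pair is realised by $Z_{ij}=U_iU'_j/\sum_lU_l$, with $0/0=0$. The cost is the common total.

### Lower bound

Every control satisfies $U_i(t)\ge\sup_{s\le t}(X_i(t)-X_i(s))$, and likewise for columns. Let $M(B)=\sup_{t\ge0}(B(t)-t)$, an exponential variable of mean $\frac12$. Time reversal and Brownian scaling give
$$\gamma_n\ge\sigma^2\,\mathbb E\max\Big\{\sum_iM(B_i),\sum_jM(B_j')\Big\}=\frac{n-1}2+\frac{\sigma^2}2\,\mathbb E|\Delta|,$$
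where $\Delta=\sum_iM(B_i)-\sum_jM(B'_j)$.

Let $q_k$ be the variance of the $k$th Wiener chaos component of $M$. Then $\operatorname{Cov}(M(B_i),M(B'_j))=\sum_{k\ge1}n^{-k}q_k$. Therefore
$$\mathbb E\Delta^2=2n\sum_{k\ge1}(1-n^{1-k})q_k\ge n\sum_{k\ge2}q_k .$$
The last sum is positive because $M$ is not Gaussian. Each sum in $\Delta$ has i.i.d. terms, so $\mathbb E\Delta^4\le Cn^2$. Hölder's inequality now gives
$$\mathbb E|\Delta|\ge(\mathbb E\Delta^2)^{3/2}(\mathbb E\Delta^4)^{-1/2}\ge\sqrt n/C .$$

### Upper bound

We give almost all the idleness to the least loaded row and column, and spread the rest evenly.

Let $\eta=1/(2\sqrt n)$ and $\beta=(1-\eta)n$. On the hyperplane $\sum_iy_i=0$, consider the centred Atlas model
$$dy=\beta\big(e_{\arg\min y}-\tfrac1n\mathbf 1\big)dt+\sigma\,d(B-\bar B\mathbf 1),$$
with ties broken by index. Its drift is bounded, so it has a unique strong solution by Veretennikov's theorem. By Pal and Pitman [13, Theorem 8], it has a reversible stationary law under which the gaps $y_{(i+1)}-y_{(i)}$ are independent exponentials with rates $2\beta(1-i/n)/\sigma^2$. Start $y$ in this law, independently of the noise. Define $y'$ from $B'$ in the same way.

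**Lemma 10.** *Let $h_0=(n-1)\sigma^2/(2\beta)$ and $\zeta=\sup_{0\le t\le1}|\min_iy_i(t)+h_0|$. Then $\|\zeta\|_8\le Cn^{-1/2}$.*

*Proof.* Let $\ell_k(y)$ be the average of the $k$ smallest coordinates. It has Lipschitz constant at most $k^{-1/2}$, and
$$\ell_k-\ell_1=\sum_{i<k}(1-i/k)\,(y_{(i+1)}-y_{(i)}).$$
The summands are independent exponentials with means at most $\sigma^2/(2\beta)\le1/n$. Since $\ell_n=0$, we get $\mathbb E\ell_1=-h_0$. For $k'=\min(2k,n)$, the centred function $F_k=\ell_{k'}-\ell_k-\mathbb E(\ell_{k'}-\ell_k)$ satisfies
$$\|F_k(y(0))\|_8\le C\sqrt k/n,\qquad\operatorname{Lip}F_k\le2/\sqrt k .$$

We use the Lyons–Zheng forward–backward decomposition. For smooth $F$, apply Itô's formula to $y$ and to its time reversal on $[0,s]$, and subtract. By reversibility the drift terms cancel, leaving increments of two martingales whose quadratic variations are at most $s(\operatorname{Lip}F)^2$. The Burkholder–Davis–Gundy inequality gives
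$$\Big\|\sup_{t\le s}|F(y(t))-F(y(0))|\Big\|_8\le C\sqrt s\,\operatorname{Lip}F .$$
This extends to Lipschitz $F$ by uniform approximation.

Cover $[0,1]$ by at most $2(n/k)^2$ intervals of length $s=(k/n)^2$. Using stationarity and summing eighth moments,
$$\Big\|\sup_{t\le1}|F_k(y(t))|\Big\|_8\le C\Big(\frac nk\Big)^{1/4}\frac{\sqrt k}n=C\Big(\frac kn\Big)^{1/4}n^{-1/2}.$$
The sum of $F_k$ over the powers of two $k<n$ is $-\ell_1-h_0$. Summing the bounds proves the lemma. ∎

Now define
$$h(t)=\max\{-\min_iy_i(t),\,-\min_jy'_j(t)\},\qquad x(t)=\sigma\bar B(t)-\eta t,$$
$$I(t)=\sup_{s\le t}\big(h(s)-x(s)\big),\qquad m=x+I .$$
Set $U=y+m\mathbf 1$ and $U'=y'+m\mathbf 1$. Since $m\ge h$, both vectors are nonnegative, and both have total $nm$. Moreover,
$$U_i(t)-X_i(t)=y_i(0)+I(t)+\beta\int_0^t1_{\{\arg\min y(s)=i\}}\,ds$$
is nonnegative and nondecreasing, and the same holds for columns. So this is a BCP control.

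To bound its cost, write
$$m(t)\le h_0+\sup_{s\le t}\Big[h(s)-h_0-\frac\eta2(t-s)\Big]+\sup_{s\le t}\Big[\sigma\big(\bar B(t)-\bar B(s)\big)-\frac\eta2(t-s)\Big].$$
The second supremum has mean at most $\sigma^2/(n\eta)\le2n^{-1/2}$. For the first, split time into unit intervals backwards from $t$, and treat $y$ and $y'$ separately. By stationarity and Lemma 10, its mean is at most
$$2\sum_{k\ge0}\mathbb E(\zeta-\eta k/2)_+\le2\,\mathbb E\zeta+2\,\mathbb E\zeta^2/\eta\le Cn^{-1/2}.$$
Finally, $h_0\le1/(2(1-\eta))\le\frac12+Cn^{-1/2}$. Hence
$$\gamma_n\le n\sup_t\mathbb Em(t)\le n/2+C\sqrt n ,$$
which completes the proof of Theorem 2. ∎
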